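\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ul}{{\rm ul}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Weak Continuity of the Benjamin-Ono Flow:\\
the Sharp Threshold and Data without Decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Benjamin-Ono flow is weakly continuous in $H^s(\R)$ exactly
when $s>-1/2$. Spatial decay is not needed: it suffices that the linear
evolution of the data be bounded in uniformly local $H^s$. In particular,
smooth bounded data give unique global smooth solutions. At the endpoint we
prove global well-posedness in $H^{-1/2,\sqrt{\log}}(\R)$ and find the exact
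radius of the balls of that space on which the flow is weakly continuous. The
example which fixes this radius also shows ill-posedness in $H^{-1/2}(\R)$.
\end{abstract}

\section{Introduction}

This paper is concerned with weak limits of real solutions of the Cauchy problem
for the Benjamin-Ono equation
$$
\left\{\begin{array}{l}
\partial_tu=\partial_x(|D|u-u^2),\quad x\in\R,\ t\in\R,\\
u(x,0)=\phi(x),\quad x\in\R,
\end{array}\right.
\eqno{(1.1)}
$$
where $D=-i\partial_x$. The substitution $u(x,t)\mapsto-2u(-x,t)$ gives the
normalization used in \cite{CK}.

The equation describes long internal waves in a deep fluid. Ionescu and Kenig
\cite{IK} proved global well-posedness in $H^s(\R)$ for $s\geq0$, and Killip,
Laurens and Vi\c{s}an \cite{KLV} reached all $s>-1/2$. The flow map $S(t)$ is the
continuous extension of the one on $H^\infty(\R)$. It maps bounded sets of $H^s$
to bounded sets, locally uniformly in $t$; see \cite[Theorem 1.1]{IK} and
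\cite[Theorem 1.2]{KLV}. We ask when $S(t)$ is weakly continuous, always in the
sequential sense. The question arises in rigidity proofs of the asymptotic
stability of solitons, such as \cite{KM}.

Cui and Kenig \cite{CK} proved weak continuity in $L^2(\R)$, and Molinet and
Pilod \cite{MP} gave a shorter proof. Both arguments use the function spaces of
the $L^2$ theory. On the torus, G\'erard, Kappeler and Topalov \cite{GKT} proved
weak continuity in $H^s$ for $-1/2<s\leq0$ and ill-posedness in $H^{-1/2}$. (The
contrary assertion for $L^2(\mathbb T)$ quoted in \cite{CK} has been withdrawn;
see \cite[Remark 1]{GKT}.) There weak continuity follows from well-posedness by
Rellich's theorem, which is not available on the line. G\'erard and Topalov
\cite{GT} extended the periodic flow to $H^{-1/2,\sqrt{\log}}(\mathbb T)$ and
showed that it is not weakly continuous in that space.

Our starting point is G\'erard's explicit formula \cite{G}. It was extended to
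$L^2(\R)$ by Chen \cite{Ch} and to $H^s(\R)$, $s>-1/2$, by Pan and Tian
\cite{PT1}. The unitary operators behind it were constructed for $L^2$ data by
Badreddine, Killip and Vi\c{s}an \cite{BKV}. These constructions pass to the limit
along data that converge in norm. For data without decay there are local or
long-time results \cite{J,Pa,Sc,W}, and global ones for special classes such as
periodic data and bounded sums of solitons \cite{PT2}. We know of no earlier
global result for general smooth bounded data, or for general smooth
quasi-periodic data.

Below we write $u_n(t)=S(t)\phi_n$ and $u(t)=S(t)\phi$. Our first result is the
following.
\medskip

{\bf Theorem 1.1}\ \ {\em Let $s>-1/2$, and let $\phi_n$ converge weakly to
$\phi$ in $H^s(\R)$. Then:

$(i)$ $u_n$ and $u$ belong to $L^2_\loc(\R^2)$ and solve $(1.1)$ in the sense of
distributions, and $u_n\to u$ strongly in $L^2_\loc(\R^2)$.

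$(ii)$ For every $T>0$ and $\varphi\in H^{-s}(\R)$,}
$$
\lim_{n\to\infty}\sup_{|t|\leq T}|(u_n(t)-u(t),\varphi)|=0.
\eqno{(1.2)}
$$

To dispense with decay, let
$V\phi(x,\xi)=\int\phi(x')e^{-(x'-x)^2}e^{-i\xi x'}dx'$, and let $E^s_T$ be the
space of real tempered distributions for which
$$
\|\phi\|_{E^s_T}^2=\sup_{x\in\R,\ |t|\leq T}\int\la\xi\ra^{2s}
|V\phi(x+2t\xi,\xi)|^2d\xi<\infty .
\eqno{(1.3)}
$$
Thus $E^s_0$ is the uniformly local space $H^s_\ul$. The norm (1.3) measures, in
$H^s$, the wave packets that the linear flow brings to one unit interval at one
time. We have $|V\phi(x,\xi)|\leq C(|\hat\phi|*e^{-(\cdot)^2/4})(\xi)$, and
$|V\phi|\leq C\la\xi\ra^{-a}$ for $\phi$ in the H\"older space $C^a$, $0<a<1$.
Hence every $E^s_T$ contains $H^s(\R)$, the periodic $H^s$ distributions of any
period, and $C^a$ for $a>s+1/2$.
\medskip

{\bf Theorem 1.2}\ \ {\em Let $-1/2<s<0$ and $T>0$.

$(a)$ The maps $S(t)$, $|t|\leq T$, have a unique extension from $H^\infty(\R)$
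to maps $E^s_T\to H^s_\ul$ with the following property. If $\phi_n$ is bounded in
$E^s_T$ and converges to $\phi$ in the sense of distributions, then $u_n(t)$ is
bounded in $H^s_\ul$ uniformly in $n$ and $|t|\leq T$, and $(1.2)$ holds for every
Schwartz function $\varphi$.

$(b)$ If $\phi$ is bounded together with all its derivatives, then $S(t)\phi$ is
a global smooth solution of $(1.1)$, and it is the only one.}
\medskip

A {\em smooth solution} means one that is bounded, with all its derivatives, on
every strip $|t|\leq T$. Theorem 1.2 gives a common proof of weak continuity on
the line and on the torus. We do not claim that $S(t)$ preserves $E^s_T$. For
rough data without decay, $S(t)\phi$ is a solution only in the sense of being the
limit of smooth solutions, as in \cite{GKT}.

For the endpoint, let $X=H^{-1/2,\sqrt{\log}}(\R)$ be the real Hilbert space with
the equivalent norms
$$
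\|\phi\|_{X_\kappa}^2=\frac1{4\pi^2}\int|\hat\phi(\xi)|^2
\frac{\log(1+|\xi|/\kappa)}{|\xi|}\,d\xi,\qquad\kappa\geq1 .
\eqno{(1.4)}
$$

{\bf Theorem 1.3}\ \ {\em $(a)$ The maps $S(t)$ extend to a group on $X$, and
$(t,\phi)\mapsto S(t)\phi$ is continuous from $\R\times X$ to $X$.

$(b)$ If $\phi_n$ converges weakly to $\phi$ in $X$ and
$\limsup_n\|\phi_n\|_{X_\kappa}<1$ for some $\kappa$, then assertion $(i)$ of
Theorem 1.1 holds, and so does $(1.2)$ for all $T>0$ and $\varphi\in X^*$.}
\medskip

Neither the exponent $-1/2$ nor the constant $1$ can be improved.
\medskip

{\bf Theorem 1.4}\ \ {\em Let
$$
\phi_\eps(x)=\frac1{\log(1/\eps)}\,\frac{2\eps}{x^2+\eps^2}.
$$
As $\eps\to0$, $\phi_\eps\to0$ strongly in $H^{-1/2}(\R)$ and weakly in $X$, and
$\|\phi_\eps\|_{X_1}$ tends to $1$ from below. For every $t\neq0$,
$S(t)\phi_\eps$ converges, locally uniformly outside a discrete set, to a
function which is not identically zero.}
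\medskip

Thus, for $s\leq-1/2$ and $t\neq0$, no extension of $S(t)$ to $H^s(\R)$ is
continuous at $0$, even from the norm topology to distributions. Also, $S(t)$ is
weakly continuous on the ball $\|\phi\|_{X_1}\leq r$ if and only if $r<1$.

The paper is organized as follows. Section 2 recalls the Lax structure and puts
the explicit formula in a form suited to weak limits. Section 3 contains the a
priori estimates. Theorems 1.1--1.3 are proved in Section 4 and Theorem 1.4 in
Section 5.
\medskip

{\bf Notations}:
\begin{itemize}
\item $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, $(f,g)=\int f\bar g\,dx$,
$\la\xi\ra=(1+\xi^2)^{1/2}$, and $\|f\|_{a,\kappa}=\|(|D|+\kappa)^af\|_2$ for
$\kappa\geq1$.
\item $\Pi$ is the projection onto nonnegative frequencies, $H^a_+=\Pi H^a$ and
$L^2_+=H^0_+$. For $y=\Im z>0$ put $k_z(x)=\frac{i}{2\pi(x-\bar z)}$. Then
$\hat k_z=e^{-i\bar z\xi}1_{\xi>0}$, $\|k_z\|_2^2=1/(4\pi y)$, and $f(z)=(f,k_z)$
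is the holomorphic extension of $f\in L^2_+$.
\item $C_b^\infty$ consists of the functions bounded with all derivatives. Data,
solutions and potentials $q$ are real-valued.
\item $\rho_\delta=\delta^{-1}\rho(\cdot/\delta)$, where $\rho\in C_0^\infty(\R)$,
$\rho\geq0$ and $\int\rho=1$. Convolution with $\rho_\delta$ is in $x$ only.
\end{itemize}

\section{Review of the Lax structure}

For $q\in C_b^\infty$ we have
$$
|D|q(x)=\frac1{2\pi}\int\frac{2q(x)-q(x+h)-q(x-h)}{h^2}\,dh .
\eqno{(2.1)}
$$
On $L^2_+$ define $T_qf=\Pi(qf)$, $L_q=D-T_q$ and $B_q=i(T_{|D|q}-T_q^2)$. The
operator $L_q$ is self-adjoint, and $L_q^j$ has domain $H^j_+$. The Lax identity
$[B_q,L_q]=-T_{\partial_x(|D|q-q^2)}$ is classical for $q\in H^\infty$ (see
\cite{G}). It extends to $C_b^\infty$ by cutting off $q$ and using (2.1).

Let $u$ be a smooth solution with datum $\phi$. Solve $W'=B_{u(t)}W$, $W(0)=I$,
and set $U(t)=W(t)e^{itL_\phi^2}$. Then $U(t)$ is unitary, it is an automorphism
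of each $H^j_+$, and
$$
L_{u(t)}=U(t)L_\phi U(t)^*,\qquad \partial_tU=PU\ \mbox{ on }H^\infty_+ .
\eqno{(2.2)}
$$
Here $P=B_u+iL_u^2$ is the skew-symmetric operator used in \cite{KLV}:
$$
\begin{aligned}
Pf&=iD^2f-2iD\Pi(uf)+i(|D|u+Du)f\\
&=iD^2f-2i\Pi(uDf)+i\Pi\big((|D|u-Du)f\big).
\end{aligned}
\eqno{(2.3)}
$$
If $u$ is the $H^\infty$ solution with datum $\phi\in H^\infty$, then (1.1) reads
$\partial_t\Pi u=P\Pi u$, so that
$$
\Pi u(t)=U(t)\Pi\phi .
\eqno{(2.4)}
$$

The next lemma is a dual form of G\'erard's formula \cite{G}. We give the proof,
which follows his use of the shifts $e^{i\eta x}$, because $u$ need not decay.
\medskip

{\bf Lemma 2.1}\ \ {\em The function $\psi=\psi_{t,z}:=U(t)^*k_z\in H^\infty_+$
satisfies}
$$
(x-\bar z)\psi-2tL_\phi\psi=\frac i{2\pi}.
\eqno{(2.5)}
$$

{\it Proof}:\ \ Let $f(t')=U(t')\psi$ and $L=L_{u(t')}$. By (2.2), both $f$ and
$Lf$ are annihilated by $\partial_{t'}-P$. For $\eta>0$ put $e_\eta=e^{i\eta x}$,
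define $c_\eta$ by $\hat c_\eta=i\eta^{-1}1_{[0,\eta]}$, and let
$$
g_\eta(t')=\frac{e_\eta-1}{i\eta}f-\bar zf-2(t-t')Lf-c_\eta\in H^\infty_+ .
$$
The first line of (2.3) gives
$$
[P,e_\eta]f=e_\eta\big(2i\eta Lf+i\eta^2f-2ir_\eta(D)(uf)\big),\qquad
r_\eta(\xi)=(\xi+\eta)1_{[-\eta,0]}(\xi).
$$
Here $\|r_\eta(D)(uf)\|_2=o(\eta)$ as $\eta\to0$, locally uniformly in $t'$.

Next apply the second line of (2.3) to $c_\eta$. Since $|D|u-Du$ has nonpositive
frequencies, in the last term we may replace $u$ by $\mu(D/\eta)u$, where
$\mu\in C_0^\infty$ equals $1$ near $[-1,1]$. Now
$\|(|D|-D)\mu(D/\eta)u\|_\infty\leq C\eta\|u\|_\infty$ and
$\|c_\eta\|_2\leq\eta^{-1/2}$, so $\|Pc_\eta\|_2=O(\eta^{1/2})$. Therefore
$$
(\partial_{t'}-P)g_\eta=2(1-e_\eta)Lf+o(1)\to0\quad\mbox{in }L^2,
$$
locally uniformly in $t'$. At $t'=t$ we have $f=k_z$, so $\hat g_\eta$ is $O(1)$
on $(0,\eta)$ and $O(\eta)|\hat k_z|$ on $(\eta,\infty)$. Thus
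$\|g_\eta(t)\|_2\to0$. As $P$ is skew-symmetric, $\|g_\eta(0)\|_2\to0$ too. The
distributional limit of $g_\eta(0)$ is the difference of the two sides of (2.5).
$\quad\Box$
\medskip

For a distribution $q$ we define $T_q$ by $(T_qf,g)=\la q,f\bar g\ra$ on Schwartz
functions in $L^2_+$. The following identity requires only that this form be
bounded.
\medskip

{\bf Lemma 2.2}\ \ {\em Suppose $T_q:H^{1/2}_+\to H^{-1/2}_+$ is bounded. For
$j=1,2$ let $\psi_j\in H^{1/2}_+$ solve
$(x-\bar z_j)\psi_j-2t_jL_q\psi_j=ia_j/2\pi$, with $a_j\in\mathbb C$. Then
$$
(\bar z_1-z_2)(\psi_1,\psi_2)+2(t_1-t_2)(L_q\psi_1,\psi_2)
=\frac{a_1\bar a_2}{2\pi i}.
\eqno{(2.6)}
$$
In particular, $(2.5)$ with $\phi=q$ has at most one solution in $H^{1/2}_+$, and
any such solution satisfies $\|\psi\|_2=\|k_z\|_2$.}
\medskip

{\it Proof}:\ \ Since $\widehat{L_q\psi_j}$ is locally square integrable, the
equation says that $\hat\psi_j\in H^1_\loc[0,\infty)$, $\hat\psi_j(0+)=a_j$, and
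$\partial_\xi\hat\psi_j=-i(\bar z_j\hat\psi_j+2t_j\widehat{L_q\psi_j})$ for
$\xi>0$. So $\hat\psi_1\overline{\hat\psi_2}$ and its derivative are integrable on
$(0,\infty)$. Integrating the derivative and using the symmetry of $L_q$ gives
(2.6). When the two solutions and their parameters coincide, (2.6) reads
$4\pi y\|\psi\|_2^2=|a|^2$. Take $a=0$ and $a=1$. $\quad\Box$
\medskip

Finally, the potential is recovered from the operator by
$$
q=2\Re\frac{T_qk_z}{k_z}-4\pi y\,(T_qk_z,k_z).
\eqno{(2.7)}
$$
For $q\in H^\infty$ this follows from
$T_qk_z=(\Pi q+\overline{\Pi q(z)})k_z$. It extends to $C_b^\infty$ by cutting
off.

\section{Preliminary estimates}

We begin with data that need not decay. Fix $\sigma=-s\in(0,1/2)$. For a nonzero
Schwartz function $G_1$ let $V_{G_1}f(x,\xi)=(f,e^{i\xi\cdot}G_1(\cdot-x))$, so
that $V=V_G$ with $G(x)=e^{-x^2}$. A weight $\omega$ on $\R^2$ is {\em moderate}
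if $\omega(p+p')\leq C\la p'\ra^N\omega(p)$. We then write
$\|f\|_\omega=\|\omega Vf\|_{L^2(\R^2)}$.

We use the inequality $|V_{G_1}f|\leq C|V_{G_2}f|*|V_{G_1}G_2|$ of
\cite[Lemma 11.3.3]{Gr}. It shows that another window gives an equivalent norm.
It also shows that $\mu(D)$ is bounded for $\|\cdot\|_\omega$ if
$\mu\in C_b^\infty$, because applying $\mu(D)$ replaces $G$ by the windows
$\bar\mu(D+\xi)G$, which are bounded in the Schwartz space. The constants depend
on $\omega$ only through $C$ and $N$. For $\omega=(|\xi|+\kappa)^a$, Plancherel's
theorem gives $\|f\|_\omega\approx\|f\|_{a,\kappa}$. Moreover,
$$
V_{G^2}(qf)(x,\cdot)=(2\pi)^{-1}Vq(x,\cdot)*Vf(x,\cdot).
\eqno{(3.1)}
$$
Put $N_\kappa(q)=\sup_x\|G(\cdot-x)q\|_{-\sigma,\kappa}$. This is continuous and
nonincreasing in $\kappa$, and
$N_\kappa\leq N_1\leq\kappa^\sigma N_\kappa$, with
$N_1\approx\|\cdot\|_{H^s_\ul}$.
\medskip

{\bf Lemma 3.1}\ \ {\em Let $a\in\{\sigma,\frac12,1-\sigma\}$, $\Lambda\geq1$,
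$\xi_0\in\R$ and $m(\xi)=\la(\xi-\xi_0)/\Lambda\ra$. Then
$$
\|m^{a-1}(\Phi*F)\|_2\leq C\Lambda^{1/2}\|\la\xi/\Lambda\ra^{-\sigma}\Phi\|_2
\|m^aF\|_2 .
\eqno{(3.2)}
$$
Consequently, with $C_0=C_0(\sigma)$,}
$$
\|qf\|_{a-1,\kappa}\leq C_0\kappa^{\sigma-1/2}N_\kappa(q)\|f\|_{a,\kappa}.
\eqno{(3.3)}
$$

{\it Proof}:\ \ Compute the Hilbert-Schmidt norm of the kernel
$m(\xi)^{a-1}\Phi(\xi-\eta)m(\eta)^{-a}$, using
$\int\la\theta\ra^{-2a}\la\theta+\zeta\ra^{2a-2}d\theta\leq C\la\zeta\ra^{-2\sigma}$.
This gives (3.2). For (3.3), apply (3.2) to (3.1) at each $x$, with $\xi_0=0$ and
$\Lambda=\kappa$. $\quad\Box$
\medskip

In particular, if
$$
C_0\kappa^{\sigma-1/2}N_\kappa(q)\leq1/2,
\eqno{(3.4)}
$$
then $\frac12(D+\kappa)\leq L_q+\kappa\leq\frac32(D+\kappa)$ as forms on
$H^{1/2}_+$. Since $2\sigma<1$, the L\"owner-Heinz inequality then gives
$$
\|(L_q+\kappa)^{-\sigma}f\|_2\approx\|f\|_{-\sigma,\kappa}.
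\eqno{(3.5)}
$$

{\bf Lemma 3.2}\ \ {\em If $u$ is a smooth solution and $\|\phi\|_{E^s_T}\leq A$,
then $\|u(t)\|_{H^s_\ul}\leq C(s,T,A)$ for $|t|\leq T$.}
\medskip

{\it Proof}:\ \ {\it Step 1}:\ \ We show that for a suitable $y=y(s,T,A)$,
$$
\|\psi_{t,z}\|_{H^{1-\sigma}}\leq C(s,T,A)\quad\mbox{whenever }\Im z=y,\ |t|\leq T.
\eqno{(3.6)}
$$
By translation we may take $z=iy$, and we may assume $\tau:=2t\neq0$ and
$y\geq1+2T$. Put $k=k_z$ and $\chi=\psi_{t,z}-k\in H^\infty_+$. By (2.5),
$$
(x-\tau D+iy)\chi=\tau\,\Pi(Dk-\phi k-\phi\chi).
\eqno{(3.7)}
$$
Define
$$
\Lambda=\frac y{|\tau|},\quad r=\Big\la\frac xy\Big\ra,\quad
m=\Big\la\frac{x-\tau\xi}y\Big\ra,\quad
\omega=\Big(\frac rm\Big)^{1-\sigma}+m^{-\sigma}.
$$
The weights $r,m,\omega$ are moderate, uniformly in $y$ and $\tau$. In this step
$C$ depends only on $\sigma$, while $C_y$ may also depend on $y$. The following
inequalities are elementary; for the last one, treat $m\leq r$ and $m\geq r$
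separately and use $2\sigma<1$:
$$
\begin{gathered}
C^{-1}\la\xi\ra^{-1}\leq\omega\leq C\la\xi\ra,\qquad
\la\xi\ra\leq C\Lambda\max(r,m),\\
m\omega\geq\max(r,m)^{1-\sigma},\qquad
\omega/r\leq2\max(r,m)^{-\sigma}\min(r,m)^{\sigma-1}.
\end{gathered}
\eqno{(3.8)}
$$

We first treat the left side of (3.7). We have
$$
V\big((x-\tau D+iy)\chi\big)=(x-\tau\xi+iy)V\chi+V_{xG}\chi-\tau V_{DG}\chi .
$$
The last two terms have weighted norm at most $C(1+T)\|\chi\|_\omega<\infty$.
Since $m\geq1$, for $y\geq 2C(1+T)$ we obtain
$$
y\|\chi\|_{m\omega}\leq2\|(x-\tau D+iy)\chi\|_\omega<\infty .
\eqno{(3.9)}
$$

On the right side, $\Pi$ is bounded for $\|\cdot\|_\omega$. Indeed, it is the sum
of a multiplier in $C_b^\infty$ and a bounded multiplier of compact support. The
latter maps $H^{-1}$ to $H^1$, so the first inequality of (3.8) applies. The same
inequality gives $\|Dk\|_\omega\leq C_y$.

For the term $\phi\chi$, use (3.1), and apply (3.2) at fixed $x$ with
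$\xi_0=x/\tau$. Take $a=\sigma$ for the first summand of $\omega$ and $a=1-\sigma$
for the second. Since
$\la\xi/\Lambda\ra^{-\sigma}\leq\Lambda^\sigma\la\xi\ra^{-\sigma}$, we get
$$
\|\phi\chi\|_\omega\leq C\Lambda^{1/2+\sigma}A\|\chi\|_{m\omega}.
$$

For the term $\phi k$, integration by parts gives
$|Vk|\leq C_{y,N}r^{-1}\la\xi\ra^{-N}$ for all $N$. By (3.1) and (3.8),
$$
\begin{aligned}
\|\phi k\|_\omega^2&\leq C_y\|\phi\|_{\omega/r}^2
\leq C_y\Lambda^{2\sigma}\iint\la\xi\ra^{-2\sigma}
(r^{2\sigma-2}+m^{2\sigma-2})|V\phi|^2dx\,d\xi\\
&\leq C_y\Lambda^{2\sigma}A^2 .
\end{aligned}
$$
In the last step we replaced $x$ by $x+\tau\xi$ in the term containing $m$, and
used (1.3) and $2\sigma-2<-1$. Altogether,
$$
\Lambda\|\chi\|_{m\omega}\leq C\Lambda^{1/2+\sigma}A\|\chi\|_{m\omega}
+C_y\Lambda^\sigma(1+A).
$$
Since $\Lambda\geq y/2T$ and $\sigma<1/2$, we can fix $y$ so large that the first
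term is absorbed. Then (3.8) yields
$\|\chi\|_{H^{1-\sigma}}\leq C\Lambda^{1-\sigma}\|\chi\|_{m\omega}\leq C_y(1+A)$,
which proves (3.6).
\medskip

{\it Step 2}:\ \ Constants may now depend on $s,T,A$. Choose
$\kappa_0=\kappa_0(s,A)$ so that $\phi$ satisfies (3.4) for $\kappa\geq\kappa_0$.
Fix $t$, and let $\kappa$ be the least number $\geq\kappa_0$ for which $q=u(t)$
satisfies (3.4). By (2.2), $L_qk_z=U(t)L_\phi\psi_{t,z}$. Using (3.5) for both
potentials, and then (3.3) and (3.6), we find for $\Im z=y$ that
$$
\|L_qk_z\|_{-\sigma,\kappa}\approx\|L_\phi\psi_{t,z}\|_{-\sigma,\kappa}
\leq\|L_\phi\psi_{t,z}\|_{-\sigma,1}\leq C .
$$
Hence $\|T_qk_z\|_{-\sigma,\kappa}\leq C$. Multiply (2.7) by $G(\cdot-\Re z)$. The
function $G(\cdot-\Re z)/k_z$ is a translate of a fixed Schwartz function. Also
$|(T_qk_z,k_z)|\leq C\kappa^\sigma$ and
$\|G\|_{-\sigma,\kappa}\leq C\kappa^{-\sigma}$. It follows that
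$N_\kappa(q)\leq C$, with $C$ independent of $\kappa$. Either $\kappa=\kappa_0$, or
equality holds in (3.4) and so $\kappa^{1/2-\sigma}\leq C$. In both cases
$N_1(q)\leq\kappa^\sigma N_\kappa(q)\leq C$. $\quad\Box$
\medskip

{\bf Lemma 3.3}\ \ {\em If $u$ is a smooth solution and $j\geq0$ is an integer,
then for $|t|\leq T$ the norm $\|u(t)\|_{H^j_\ul}$ is bounded in terms of $j$, $T$
and an upper bound for $\|\phi\|_{C^{j+1}}$.}
\medskip

{\it Proof}:\ \ The proof of (3.9) also applies to $\omega=\la\xi\ra^{j+1}$. With
(3.7) it gives
$$
y\|\chi\|_{H^{j+1}}\leq CT\big(\|k\|_{H^{j+2}}
+\|\phi\|_{C^{j+1}}(\|k\|_{H^{j+1}}+\|\chi\|_{H^{j+1}})\big).
$$
So $\|\psi_{t,z}\|_{H^{j+1}}\leq C$ on a suitable line $\Im z=y$. Writing
$q=u(t)$, we get $\|L_q^lk_z\|_2=\|L_\phi^l\psi_{t,z}\|_2\leq C$ for
$l\leq j+1$. The case $l=1$ and (2.7) bound $q$ in $H^0_\ul$.

Suppose $q$ is bounded in $H^{l-1}_\ul$, where $1\leq l\leq j$. For $0\leq i<l$ we
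have $\|qf\|_{H^i}\leq C\|f\|_{H^{i+3/4}}$, and hence
$\|f\|_{H^{i+1}}\leq C(\|L_qf\|_{H^i}+\|f\|_2)$ for $f\in H^\infty_+$. By
iteration, $\|f\|_{H^l}\leq C\sum_{i\leq l}\|L_q^if\|_2$. Taking $f=L_qk_z$ and
using (2.7), we bound $q$ in $H^l_\ul$. The lemma follows by induction.
$\quad\Box$
\medskip

We turn to the space $X$. Put
$K_\kappa(q)=(D+\kappa)^{-1/2}T_q(D+\kappa)^{-1/2}$. Its kernel in Fourier
variables is
$(2\pi)^{-1}\hat q(\xi-\eta)(\xi+\kappa)^{-1/2}(\eta+\kappa)^{-1/2}$ for
$\xi,\eta>0$, so its Hilbert-Schmidt norm is exactly $\|q\|_{X_\kappa}$. For
$M>0$ and $0<c<1$ let
$$
\A(\kappa,M,c)=\{q\in X:\ \|q\|_{X_\kappa}\leq M,\ K_\kappa(q)\leq1-c\}.
$$
This set is convex, closed and translation invariant. On it, for all
$\varkappa\geq\kappa$,
$$
c(D+\varkappa)\leq L_q+\varkappa\leq(1+M)(D+\varkappa).
\eqno{(3.10)}
$$
We use the conserved quantities of Talbut \cite{T} and of \cite{KLV}:
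$$
\alpha_\kappa(q)=-\log{\det}_2(1-K_\kappa(q))=\tr F(K_\kappa(q)),\qquad
\beta_\varkappa(q)=((L_q+\varkappa)^{-1}\Pi q,\Pi q),
$$
where $F(\mu)=-\mu-\log(1-\mu)$. The function $\alpha_\kappa$ is norm continuous
on $\A(\kappa,M,c)$. With $K=K_\kappa(q)$ and $H=K_\kappa(q'-q)$, its second
derivative at $q$ in the direction $q'-q$ is
$\|(1-K)^{-1/2}H(1-K)^{-1/2}\|_{HS}^2$. So for $q,q'\in\A(\kappa,M,c)$,
$$
\alpha_\kappa(q')\geq\alpha_\kappa(q)+\tr[K(1-K)^{-1}H]
+\frac{\|q'-q\|_{X_\kappa}^2}{2(1+M)^2}.
\eqno{(3.11)}
$$

{\bf Lemma 3.4}\ \ {\em If $\phi\in\A(\kappa,M,c)\cap H^\infty$, then
$\alpha_\kappa(u(t))=\alpha_\kappa(\phi)$ and $u(t)\in\A(\kappa,M',c')$ for all
$t$, where $M'$ and $c'$ depend only on $M$ and $c$.}
\medskip

{\it Proof}:\ \ Let $q\in H^\infty$, and let $\lambda$ be so large that
$\|q\|_{X_\lambda}<1$. For $l\geq2$,
$$
\tr K_\lambda(q)^l=\frac1{(2\pi)^l}\int_{(\lambda,\infty)^l}
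\frac{\hat q(\xi_1-\xi_2)\cdots\hat q(\xi_l-\xi_1)}{\xi_1\cdots\xi_l}\,d\xi .
$$
By cyclic symmetry this is $l$ times the integral over the region where
$\xi_1=\varkappa$ is the smallest variable. That integral equals
$$
\frac1{2\pi}\int_\lambda^\infty
\big((R_\varkappa T_q)^{l-2}R_\varkappa\Pi q,\Pi q\big)\frac{d\varkappa}\varkappa,
\qquad R_\varkappa=(D+\varkappa)^{-1}.
$$
Summing over $l$ gives
$\alpha_\lambda(q)=(2\pi)^{-1}\int_\lambda^\infty\beta_\varkappa(q)\,d\varkappa/\varkappa$.
All series and integrals converge absolutely, as one sees on replacing $\hat q$
by $|\hat q|$.

By (2.2) and (2.4), $\beta_\varkappa$ is conserved. Hence
$\det_2(1-K_\lambda(u(t)))=\det_2(1-K_\lambda(\phi))$ for large $\lambda$, and for
all $\lambda>0$ by analyticity. Since $L_{u(t)}+\kappa\geq c\kappa$ by (2.2), the
eigenvalues of $K_\kappa(u(t))$ are less than $1$. As $F(\mu)\leq\mu^2/2c$ for
$\mu\leq1-c$, we obtain
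$$
\tr F(K_\kappa(u(t)))=\alpha_\kappa(\phi)\leq M^2/2c .
$$
Finally, $F(\mu)\geq\mu^2/(2+2|\mu|)$ for $\mu<1$, which gives $M'$, and
$F(\mu)\to\infty$ as $\mu\to1$, which gives $c'$. $\quad\Box$
\medskip

The last estimate is a local smoothing inequality, in the spirit of Kato's theory
of smooth operators.
\medskip

{\bf Lemma 3.5}\ \ {\em Let $\phi\in\A(\kappa,M,c)\cap H^\infty$. For
$f\in H^\infty_+$ and $x\in\R$,
$$
\int_\R|(U(t)f)(x+2\kappa t)|^2dt\leq\tfrac12((L_\phi+\kappa)^{-1}f,f).
\eqno{(3.12)}
$$
Moreover, for each bounded $Q\subset\R^2$,
$\|u-\rho_\delta*u\|_{L^2(Q)}\to0$ as $\delta\to0$, uniformly for such $\phi$.}
\medskip

{\it Proof}:\ \ Let $z_t=x+2\kappa t+iy$ and $\psi_t=\psi_{t,z_t}$. By (2.6),
$$
2(t-t')((L_\phi+\kappa)\psi_t,\psi_{t'})=\frac1{2\pi i}+2iy(\psi_t,\psi_{t'}).
$$
For $a\in C_0^\infty(\R)$ put $\Psi_\lambda=\int a(t)e^{-i\lambda t}\psi_t\,dt$ and
$I(\lambda)=((L_\phi+\kappa)\Psi_\lambda,\Psi_\lambda)$. The last identity gives
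$$
I'(\lambda)=-\frac{|\hat a(\lambda)|^2}{4\pi}+y\|\Psi_\lambda\|_2^2 .
$$
Since $t\mapsto\psi_t$ is continuous in $H^1$, the Riemann-Lebesgue lemma gives
$I(+\infty)=0$. Hence $I(0)\leq\frac12\|a\|_2^2$, and
$$
\Big|\int\overline{a(t)}\,(U(t)f)(z_t)\,dt\Big|^2=|(f,\Psi_0)|^2
\leq\tfrac12\|a\|_2^2\,((L_\phi+\kappa)^{-1}f,f).
$$
Let $y\to0$; then (3.12) follows by duality.

Next let $N\geq2\kappa$, $f_1=1_{(-\infty,N]}(L_\phi)\Pi\phi$ and
$f_2=\Pi\phi-f_1$. Both lie in $H^\infty_+$. By the spectral theorem, (3.10) and
(1.4),
$$
((L_\phi+\kappa)f_1,f_1)\leq(N+\kappa)^2\beta_\kappa(\phi)\leq CN^2,
$$
$$
((L_\phi+\kappa)^{-1}f_2,f_2)\leq2\beta_N(\phi)
\leq C\int\frac{|\hat\phi|^2\,d\xi}{|\xi|+N}\leq\frac C{\log(N/\kappa)} .
$$
The first bound, (2.2) and Lemma 3.4 give $\|U(t)f_1\|_{H^{1/2}}\leq CN$. The
second bound and (3.12) control $U(t)f_2$ in $L^2$ of any bounded set. Since
$u=2\Re(Uf_1+Uf_2)$, for $\delta\leq1$ we get
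$$
\|u-\rho_\delta*u\|_{L^2(Q)}\leq C_Q\big(N\delta^{1/2}+(\log(N/\kappa))^{-1/2}\big).
$$
Take $N=\delta^{-1/4}$ for small $\delta$. $\quad\Box$

\section{The proofs of Theorems 1.1--1.3}

Call a set $\B$ {\em admissible} if it is a closed ball of $H^{-\sigma}_\ul$ for
some $0<\sigma<1/2$, or one of the sets $\A(\kappa,M,c)$. We give $\B$ the topology
of distributions, in which it is compact and metrizable. On $\B$ this topology
coincides with that of tempered distributions, and in the second case with the
weak topology of $X$. By (3.3) or (3.10) there is $c>0$ such that, for all large
$\kappa$ and all $q\in\B$,
$$
c(D+\kappa)\leq L_q+\kappa\leq c^{-1}(D+\kappa).
\eqno{(4.1)}
$$
Furthermore, if $q_n\to q$ in $\B$, then
$$
T_{q_n}f\to T_qf\ \mbox{ in }H^{-1/2}_+\quad\mbox{for every }f\in H^{1/2}_+ .
\eqno{(4.2)}
$$
Indeed, by (4.1) we may assume that $f$ is Schwartz. Then $\la x\ra q_nf$ is
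bounded in $H^{-\sigma}$ or in the complexification of $X$. Both norms have weights
that dominate that of $H^{-1/2}$ by a factor tending to infinity. So $q_nf$ is
precompact in $H^{-1/2}$ by Rellich's criterion, and (4.2) follows.

By (4.2) and approximation, (2.7) holds on admissible sets. By (4.1), (4.2) and
the resolvent identity, $(L_{q_n}+\kappa)^{-1}\to(L_q+\kappa)^{-1}$ strongly as
operators from $H^{-1/2}_+$ to $H^{1/2}_+$.

The next lemma reduces weak continuity to a priori bounds. Its point is that, by
Lemma 2.2, the functions $\psi_{t,z}$ cannot lose mass in a weak limit.
\medskip

{\bf Lemma 4.1}\ \ {\em Let $\B$ and $\B'$ be admissible. Let $u_n$ be smooth
solutions with $u_n(0)=\phi_n\to\phi$ in $\B$. Suppose $t_n\to t$ and
$u_n(t_n)\in\B'$. Then $u_n(t_n)$ converges in $\B'$, and the limit depends only
on $\phi$ and $t$.}
\medskip

{\it Proof}:\ \ Take $\kappa$ large and let $\psi^n_z=U_n(t_n)^*k_z$. By (2.2) and
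(4.1),
$$
c\|\psi^n_z\|_{1/2,\kappa}^2\leq((L_{\phi_n}+\kappa)\psi^n_z,\psi^n_z)
=((L_{u_n(t_n)}+\kappa)k_z,k_z)\leq C_z .
$$
Let $\psi$ be a weak limit point of $\psi^n_z$ in $H^{1/2}_+$. By (4.2) and the
symmetry of $T_{\phi_n}$, along the subsequence $L_{\phi_n}\psi^n_z$ converges
weakly to $L_\phi\psi$. So $\psi$ solves (2.5). By Lemma 2.2, $\psi=\psi_z$ is
determined by $(\phi,t,z)$, and $\|\psi_z\|_2=\|k_z\|_2=\|\psi^n_z\|_2$. Hence
$\psi^n_z\to\psi_z$ strongly in $L^2$.

Now let $q\in\B'$ be any limit point of $u_n(t_n)$. By (2.2),
$$
((L_{u_n(t_n)}+\kappa)^{-1}k_z,k_{z'})
=((L_{\phi_n}+\kappa)^{-1}\psi^n_z,\psi^n_{z'}).
$$
Passing to the limit, we find that for all large $\kappa$ and all $z,z'$ in the
upper half-plane,
$$
((L_q+\kappa)^{-1}k_z,k_{z'})=((L_\phi+\kappa)^{-1}\psi_z,\psi_{z'}).
$$
The functions $k_z$ span a dense subspace of $H^{-1/2}_+$. So this identity
determines $L_q$, and then (2.7) determines $q$. $\quad\Box$
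\medskip

{\it Proof of Theorems 1.1--1.3}:\ \ The argument has five steps.
\medskip

{\it Step 1}:\ \ We construct the extensions. Let $\mathcal C$ be a closed ball of
$E^s_T$ or a set $\A(\kappa,M,c)$. Each $\phi\in\mathcal C$ is a distributional
limit of $H^\infty$ functions lying in a fixed set of the same kind. In the second
case use $\rho_{1/n}*\phi$, which lies in $\mathcal C$ and converges in norm. In
the first case use $\zeta(x/n)(\rho_{1/n}*\phi)$, where $\zeta\in C_0^\infty$ is
real and equals $1$ near $0$. These functions are bounded in $E^s_T$, because the
norm (1.3) is translation invariant and
$\|e^{i\eta x}\phi\|_{E^s_T}\leq C\la\eta\ra\|\phi\|_{E^s_T}$.

By Lemma 3.2 or Lemma 3.4, the corresponding solutions remain in one admissible
set $\B'$ for $|t|\leq T$. By Lemma 4.1 they converge at each such time. We define
$S(t)\phi\in\B'$ as the limit. It is independent of all choices, and on $H^s(\R)$,
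$s>-1/2$, it agrees with the known flow.

Let $\phi_n\to\phi$ in $\mathcal C$ and $t_n\to t$ in $[-T,T]$. Choose smooth
approximants $\tilde\phi_n$ as above so that both the distance from
$\tilde\phi_n$ to $\phi_n$ and the distance from $S(t_n)\tilde\phi_n$ to
$S(t_n)\phi_n$ are less than $1/n$, in the metrics of the admissible sets
involved. Lemma 4.1 applied to $\tilde\phi_n$ shows that
$$
S(t_n)\phi_n\to S(t)\phi\quad\mbox{in }\B'.
\eqno{(4.3)}
$$
Since $[-T,T]$ is compact, this joint continuity implies (1.2) for Schwartz
$\varphi$, and for $\varphi\in X^*$ in the second case. Theorem 1.2$(a)$ follows,
uniqueness of the extension being a consequence of the approximation above.
\medskip

{\it Step 2}:\ \ We prove Theorem 1.2$(b)$. Let $\phi\in C_b^\infty$ and
$\phi_n=\zeta(x/n)\phi$. By Lemma 3.3 and the equation, all derivatives of $u_n$
are bounded on each strip, uniformly in $n$. By Step 1 and the Arzel\`a-Ascoli
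theorem, $u_n\to u$ locally uniformly with all derivatives. Using (2.1) and
dominated convergence we pass to the limit in (1.1), so $u$ is a smooth solution.
If $\tilde u$ is another one with datum $\phi$, then Lemma 4.1 applied to the
constant sequence $\tilde u$ gives $\tilde u(t)=S(t)\phi$.
\medskip

{\it Step 3}:\ \ We prove Theorem 1.3$(a)$. Given $\phi\in X$, choose $\kappa$ with
$\|\phi\|_{X_\kappa}<1/2$. Then a neighborhood of $\phi$ lies in
$\A(\kappa,\frac12,\frac12)$, so $S(t)$ is defined on all of $X$. The group law
passes from smooth data to $X$ by (4.3), since Lemma 3.4 keeps the solutions in
one set $\A(\kappa,M',c')$.

By (3.11), $\alpha_\kappa$ is weakly lower semicontinuous on each set
$\A(\kappa,M,c)$. Mollifying $\phi$ and using Lemma 3.4, we get
$\alpha_\kappa(S(t)\phi)\leq\alpha_\kappa(\phi)$. The same argument for the datum
$S(t)\phi$ and the time $-t$ gives equality.

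Now let $\phi_n\to\phi$ in norm and $t_n\to t$. Then $q_n=S(t_n)\phi_n$ converges
weakly to $q=S(t)\phi$, and
$\alpha_\kappa(q_n)=\alpha_\kappa(\phi_n)\to\alpha_\kappa(\phi)=\alpha_\kappa(q)$.
In (3.11) with $q'=q_n$, the trace term tends to zero by weak convergence. Hence
$q_n\to q$ in norm.
\medskip

{\it Step 4}:\ \ We prove Theorem 1.3$(b)$. For some $c>0$, $\phi$ and all $\phi_n$
with $n$ large lie in $\A=\A(\kappa,1,c)$. So (1.2) was proved in Step 1. The
functions $\rho_\delta*u$ are bounded uniformly for data in $\A$, for each fixed
$\delta$. By weak limits, therefore, every solution with datum in $\A$ lies in
$L^2_\loc(\R^2)$, and the second assertion of Lemma 3.5 holds uniformly on all of
$\A$. For fixed $\delta$, $\rho_\delta*u_n\to\rho_\delta*u$ pointwise and boundedly,
by (1.2). It follows that $u_n\to u$ in $L^2_\loc(\R^2)$.

Applying this to the mollifications of any datum in $X$, we may pass to the limit
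in the quadratic term of (1.1). The linear term passes to the limit by weak
convergence in $X$. So all these solutions satisfy (1.1) in the sense of
distributions.
\medskip

{\it Step 5}:\ \ We prove Theorem 1.1. If $\phi_n$ is bounded in $H^s(\R)$ with
$s>-1/2$, then $\sup_n\|\phi_n\|_{X_\kappa}\to0$ as $\kappa\to\infty$. So Theorem
1.3$(b)$ applies. It gives $(i)$, and (1.2) for Schwartz $\varphi$. The $H^s$
bounds recalled in the introduction extend (1.2) to all $\varphi\in H^{-s}$.
$\quad\Box$
\medskip

{\bf Remark}\ \ Quasi-periodicity is preserved. If $\phi(x)=f(\lambda x)$ with
$f\in C^\infty(\mathbb T^d)$ and $\lambda\in\R^d$, then $u(x,t)=f_t(\lambda x)$,
where $f_t(\theta)=[S(t)f(\theta+\lambda\,\cdot)](0)$. This function is continuous
on $\mathbb T^d$, by Theorem 1.2 and the derivative bounds of Lemma 3.3.

\section{The proof of Theorem 1.4}

For rational data the explicit formula reduces to an ordinary differential
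equation. This method is due to Blackstone, Gassot, G\'erard and Miller; see
\cite[Section 2.3]{GGM}. The logarithmic coupling in $\phi_\eps$ is the one
familiar from the renormalization of point interactions.
\medskip

{\it Step 1}:\ \ We compute the norms. Put $\nu=1/\log(1/\eps)$ and assume
$0<\nu\leq1/2$. Then $\hat\phi_\eps=2\pi\nu e^{-\eps|\xi|}$, so
$\phi_\eps\in H^\infty$ and $\|\phi_\eps\|_{H^{-1/2}}^2=O(\nu)$. Let
$h(\xi)=\int_0^\xi\eta^{-1}\log(1+\eta)\,d\eta$. This function is bounded on
$[0,1]$ and equals $\frac12\log^2\xi+O(1)$ for $\xi\geq1$. Integrating by parts,
$$
\|\phi_\eps\|_{X_1}^2=2\nu^2\int_0^\infty e^{-p}\,h\Big(\frac p{2\eps}\Big)dp
=1-2(\gamma+\log2)\nu+O(\nu^2),
$$
where $\gamma=-\int_0^\infty e^{-p}\log p\,dp>0$ is Euler's constant. This proves
the assertions about the data.
\medskip

{\it Step 2}:\ \ We solve (2.5). The data are even and $u(-x,-t)$ is a solution
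whenever $u$ is, so we may assume $t>0$. Write $u_\eps(t)=S(t)\phi_\eps$,
$\psi=\psi_{t,z}$ and $A=\nu\psi(i\eps)$. We have
$$
\phi_\eps=\frac{i\nu}{x+i\eps}-\frac{i\nu}{x-i\eps},\qquad
\Pi\phi_\eps=2\pi\nu k_{i\eps},\qquad
T_{\phi_\eps}\psi=\phi_\eps\psi+\frac{iA}{x-i\eps}.
$$
By (2.4), $\Pi u_\eps(t)(z)=(\Pi\phi_\eps,\psi)=2\pi\bar A$. The function $\psi$ is
bounded and holomorphic in the upper half-plane, and (2.5) becomes
$$
\psi'(w)+\Big(\frac{w-\bar z}{2it}+\frac\nu{w+i\eps}-\frac\nu{w-i\eps}\Big)\psi(w)
=\frac1{4\pi t}-\frac A{w-i\eps}.
$$
Restrict this to the ray $w=i\eps+\theta r$, $r>0$, where $\theta=e^{3\pi i/4}$.
With $b=2e^{-i\pi/4}$ and principal powers, an integrating factor is
$$
\mu(r)=e_\eps(r)\Big(1+\frac{b\eps}r\Big)^\nu,\qquad
e_\eps(r)=\exp\Big(-\frac{r^2}{4t}+\frac{i\theta r(\bar z-i\eps)}{2t}\Big).
$$
Thus $\partial_r(\mu\psi)=\mu\,(\frac\theta{4\pi t}-\frac Ar)$. At $r=\delta$ we
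have $\mu\psi=A\nu^{-1}(b\eps/\delta)^\nu+O(\delta^{1-\nu})$ as $\delta\to0$.
Integrating from $\delta$ to $\infty$ and letting $\delta\to0$, we get
$$
A\,\Delta_\eps=\frac\theta{4\pi t}\int_0^\infty\mu\,dr,\qquad
\Delta_\eps=\int_0^\infty(e_\eps(r)-1_{r<1})\Big(1+\frac{b\eps}r\Big)^\nu
\frac{dr}r+J_\eps ,
\eqno{(5.1)}
$$
where
$$
J_\eps=\lim_{\delta\to0}\Big[\int_\delta^1\Big(1+\frac{b\eps}r\Big)^\nu\frac{dr}r
-\frac1\nu\Big(\frac{b\eps}\delta\Big)^\nu\Big].
$$
By continuity, (5.1) also holds for real $z$, with $2\pi\bar A=\Pi u_\eps(t)(z)$.
\medskip

{\it Step 3}:\ \ We let $\eps\to0$. Substituting $r=\eps p$,
$$
\begin{aligned}
J_\eps&=-\frac{b^\nu}\nu+\int_0^1\frac{(p+b)^\nu-b^\nu}{p^{1+\nu}}\,dp
+\int_1^{1/\eps}\Big(1+\frac bp\Big)^\nu\frac{dp}p\\
&=-\frac1\nu-\log b+\log\frac1\eps+O(\nu)=-\log b+O(\nu).
\end{aligned}
$$
The two divergent terms cancel by the choice of $\nu$. Define the entire function
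$$
\Delta(x)=\int_0^\infty\big(e^{-r^2/4t+i\theta rx/2t}-1_{r<1}\big)\frac{dr}r-\log b .
$$
Since $|1+b\eps/r|^\nu\leq(1+2/r)^{1/2}$, dominated convergence shows that,
locally uniformly for $z=x\in\R$,
$$
\Delta_\eps\to\Delta(x),\qquad
\int_0^\infty\mu\,dr\to\frac{2t}{i\theta}\Delta'(x).
$$
As $\Delta'(0)\neq0$, the real zeros of $\Delta$ form a discrete set. Outside this
set, (5.1) gives the locally uniform limit
$$
u_\eps(x,t)=4\pi\Re A\ \longrightarrow\ 2\Im\frac{\Delta'(x)}{\Delta(x)} .
$$
If the limit vanished on an interval, $\Delta$ would be a constant multiple of an
entire function that is real on $\R$. Then $\Delta''(0)/\Delta'(0)$ would be real.
But this ratio is a positive multiple of $i\theta=e^{5\pi i/4}$. This proves
Theorem 1.4. $\quad\Box$

\end{document}
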